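\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\begin{frontmatter}
\title{Optimal Gaussian and bootstrap couplings for suprema of non-centered empirical processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a VC type class with constants $A,v$ and an envelope $F\in L^q(P)$, $q\ge2$. We couple the supremum of the non-centered empirical process with its Gaussian counterpart so that their $L^q$ distance is at most $C_q(v\log A)^{1-1/q}\|F\|_{P,q}\,n^{1/q-1/2}$. The same bound holds for the multiplier and empirical bootstraps. It is optimal in $n$, $v$ and $A$, has no factor $\log n$, and needs no condition on the variances or on the complexity of the drift. For bounded classes the mean distance is $O(v\log(An)/\sqrt n)$. The main tool is a lower bound on the growth of the Gaussian measure of a polyhedron under dilation.
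\end{abstract}

\begin{keyword}
coupling \sep empirical process \sep bootstrap \sep Gaussian approximation \sep supremum \sep Wasserstein distance
\MSC[2020] 60F17 \sep 62E17 \sep 62G20
\end{keyword}
\end{frontmatter}

\section{Introduction}

Throughout, $X_1^n=(X_1,\dots,X_n)$ is an i.i.d. sample from a law $P$ on a separable metric space $S$, with empirical measure $P_n$. We fix a class $\mF$ of measurable functions on $S$ with a measurable envelope $F$, and put, for $f\in\mF$,
\begin{gather*}
\bG_nf=\sqrt n(P_n-P)f,\\
\bG_n^ef=\frac1{\sqrt n}\sum_{i=1}^ne_i(f(X_i)-P_nf),\qquad
\bG_n^*f=\frac1{\sqrt n}\sum_{i=1}^n(N_i-1)f(X_i).
\end{gather*}
Here the $e_i$ are independent standard normal variables, and $(N_i)$ is multinomial with $n$ trials and equal probabilities. Both are independent of the sample. Let $G_P$ be the centered Gaussian process with the covariance of $\bG_n$ and $L^2(P)$-continuous paths. Given a drift $B:\mF\to\R$, set
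\[
Z=\sup_{f\in\mF}(B(f)+\bG_nf),
\]
and define $Z^e$ and $Z^*$ in the same way from $\bG_n^e$ and $\bG_n^*$. We want to place next to each of these a copy of $\sup_{f}(B(f)+G_Pf)$, which for the bootstraps must be independent of the sample. The probability space is assumed to carry a uniform variable independent of everything above.

This problem was studied by Chernozhukov, Chetverikov and Kato \cite{CCK14,CCK16}. Let $\mF$ be VC type with constants $A,v$, let $\|F\|_{P,q}\le b$ with $q\ge4$, and let $\sigma^2$ bound the variances. Under further moment conditions, Theorem 2.1 of \cite{CCK16} couples $Z$ with an error of order
\begin{equation}\label{eq:old}
\eta+\frac{bK_n}{\gamma^{1/q}n^{1/2-1/q}}+\frac{(b\sigma^2K_n^2)^{1/3}}{\gamma^{1/3}n^{1/6}}
\end{equation}
outside an event of probability $O(\gamma+n^{-1})$, provided $K_n^3\le n$. Here $K_n\ge v\log(A\vee n)$ also includes the entropy of the range of $B$ at scale $\eta$. The bootstrap couplings in \cite{CCK16} have terms of order $n^{-1/4}$ and $n^{-1/6}$. Couplings of the whole process, as in \cite{R94,CMU26}, are subject to the lower bounds of Beck \cite{Beck85}.

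Later progress has mostly concerned the Kolmogorov distance for maxima of $p$ sums with unit variances and arbitrary correlations. Up to logarithms, the rate went from $n^{-1/4}$ \cite{CCKK22} to $n^{-1/3}$ \cite{GZ26}. It reached $n^{-1/2}$ in the work of Lopes and Masini \cite{LM26} and of Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK26}. For the worst covariance, the bounds of \cite{CCKK26} are of order
\[
n^{-1/2}(\log p)^{3/2}(\log n)^{1/2}\quad\text{and}\quad n^{1/q-1/2}(\log p)^{3/2-1/q}(\log n)^{1/2-1/q}
\]
for bounded envelopes and envelopes in $L^q$, respectively. It is conjectured there that the factor $(\log n)^{1/2}$ in the first bound can be removed. These bounds deteriorate with the smallest variance, and a Kolmogorov bound controls quantiles only where the limiting density is bounded below. They therefore do not give the couplings below. Conversely, we do not claim to improve them in Kolmogorov distance.

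We determine the optimal rate for the coupling problem. The first and third terms of \eqref{eq:old} can be deleted, and in the second $K_n$ can be replaced by $(v\log A)^{1-1/q}$. This holds for all $q\ge2$ and all $n$, and for both bootstraps. The result has the form of Sakhanenko's inequality for partial sums \cite{S85}.

The proof starts from the Slepian--Stein interpolation used in \cite{CCK14}, with logistic smoothing as in \cite{CCKK26}. Third derivatives are controlled by a smoothed form of the \emph{facet sensitivity} of Lopes and Masini \cite{LM26}, which rests on the log-concavity of facet measures. In \cite{LM26} it is bounded by $C(\log p)^{3/2}$, using estimates from \cite{GZ26}. A coupling requires a bound \emph{relative to the density of the maximum}, and we show that this ratio is $O(\log p)$ in every $L^r$. The key step, Lemma \ref{lem:dilation}, concerns the total convex influence of De, Nadimpalli and Servedio \cite{DNS22,DNS24}. Its proof was suggested by Nazarov's normal map \cite{N03} and by the satisfiability coding lemma \cite{PPZ99}. Factors of $\log n$ are then removed by splitting the sample according to the size of the envelope. For bounded classes we use an entropic shift of the coordinates instead.

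Section \ref{sec:main} states the results, and Section \ref{sec:aux} gives three theorems on finite maxima. They are proved in Sections \ref{sec:proofs} and \ref{sec:proofsaux}. Section \ref{sec:tools} lists the known inequalities that we use.

\subsection{Notation}
The letters $C,c$ denote positive universal constants, and $C_q$ depends only on $q$. Their values may change. For vectors, $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ is the maximum norm, and $\one=(1,\dots,1)$. We write $\partial_u$ for the derivative along $u$, $\|V\|_r=(\bE|V|^r)^{1/r}$, and $\|x\|_\mF=\sup_{f\in\mF}|x(f)|$. The standard Gaussian measure and density, in any dimension, are $\Phi$ and $\varphi$.

Let $W_r(V,V')$ be the $r$-Wasserstein distance between the laws of real variables $V,V'$. For a $\sigma$-field $\mathcal C$, let $W_r(V,V'\mid\mathcal C)$ be the $L^r$ norm of the distance between their conditional laws. This quantity satisfies the triangle inequality and is at most $\|V-V'\|_r$. It increases with $\mathcal C$, since conditional couplings can be mixed.

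\section{Main results}\label{sec:main}

\begin{definition}
The class $\mF$ is \emph{VC type} with envelope $F$ and constants $A,v$ if, for each finitely supported probability $Q$ and each $\eps\in(0,1]$, it is covered by at most $(A/\eps)^v$ closed $L^2(Q)$-balls of radius $\eps\|F\|_{Q,2}$ centered in $\mF$.
\end{definition}

We use three assumptions.
\begin{enumerate}
\item[(A)] $B$ is bounded above. Moreover, $\mF$ has a countable subclass such that each $f\in\mF$ is the pointwise limit of a sequence $f_m$ from it with $B(f_m)\to B(f)$.
\item[(B)] $\mF$ is VC type with envelope $F$ and constants $A\ge e$, $v\ge1$.
\item[(C)] $\|F\|_{P,q}\le b$ for some $q\in[2,\infty)$ and $b>0$.
\end{enumerate}
Put
\[
\kappa=v\log A,\qquad \delta_n=b\,n^{1/q-1/2}.
\]

\begin{theorem}[Empirical process]\label{thm:main}
Under (A)--(C) there is a random variable $\tilde Z\stackrel d=\sup_f(B(f)+G_Pf)$ such that
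\begin{equation}\label{eq:main}
\|Z-\tilde Z\|_q\le C_q\,\kappa^{1-1/q}\delta_n
\end{equation}
and, for all $\gamma\in(0,1)$,
\begin{equation}\label{eq:tail}
\bP\Big(|Z-\tilde Z|>C_q\big[\{\kappa\log(e/\gamma)\}^{1-1/q}+\gamma^{-1/q}\big]\delta_n\Big)\le\gamma .
\end{equation}
\end{theorem}

By Markov's inequality, \eqref{eq:main} already gives the threshold $C_q\kappa^{1-1/q}\gamma^{-1/q}\delta_n$. Up to the constant, this is at most the middle term of \eqref{eq:old}.

\begin{theorem}[Multiplier bootstrap]\label{thm:MB}
Under (A)--(C) there is a random variable $\tilde Z^e\stackrel d=\tilde Z$, independent of $X_1^n$, with $\|Z^e-\tilde Z^e\|_q\le C_q\kappa^{1-1/q}\delta_n$.
\end{theorem}

\begin{theorem}[Empirical bootstrap]\label{thm:EB}
Under (A)--(C) there is a random variable $\tilde Z^*\stackrel d=\tilde Z$, independent of $X_1^n$, with $\|Z^*-\tilde Z^*\|_q\le C_q\kappa^{1-1/q}\delta_n$.
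\end{theorem}

The next theorem covers the endpoint $q=\infty$.

\begin{theorem}[Bounded classes]\label{thm:bdd}
Assume (A), (B) and $F\le b$. There is $\tilde Z\stackrel d=\sup_f(B(f)+G_Pf)$ such that
\begin{equation}\label{eq:bdd1}
\bE|Z-\tilde Z|\le\frac{Cb\,v\log(An)}{\sqrt n},
\end{equation}
and, for every $r\ge1$, with $\lambda=r(r+\kappa)$,
\begin{equation}\label{eq:bddr}
\|Z-\tilde Z\|_r\le\frac{Cb\,\lambda\log^2(e+n/\lambda)}{\sqrt n}.
\end{equation}
\end{theorem}

\begin{remark}[Euclidean balls]
Take the indicators of balls in $\R^d$, $d\ge2$, and $P$ uniform on the unit cube. Up to logarithms, the whole process cannot be coupled at a rate better than $n^{-1/(2d)}$ \cite{Beck85}, and \cite{CCK16} gives $d^{2/3}n^{-1/6}$ for the supremum. The bound \eqref{eq:bdd1} is $Cd\log(en)/\sqrt n$. So the supremum attains the one-dimensional Koml\'os--Major--Tusn\'ady rate in every fixed dimension.
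\end{remark}

\begin{proposition}[Lower bounds]\label{prop:lower}
Fix $n,b,q,A,v$ and let $B=0$.
\begin{enumerate}
\item[(i)] If $C\le\kappa\le n$, there are $P$ and $\mF$ satisfying (A)--(C) such that
\[
\bP(|V-\tilde Z|\ge c\kappa^{1-1/q}\delta_n)\ge1/2
\]
for each $V\in\{Z,Z^e,Z^*\}$ and every coupling. With $F\le b$ in place of (C), the same holds with threshold $cb\kappa/\sqrt n$.
\item[(ii)] If $0<\gamma\le c$, there are $P$ and $\mF$ satisfying (A)--(C) such that $\bP(|Z-\tilde Z|\ge\gamma^{-1/q}\delta_n/2)\ge\gamma/4$ for every coupling.
\end{enumerate}
\end{proposition}

\begin{remark}[What is and is not sharp]
For $C\le\kappa\le n$, the moment bounds in Theorems \ref{thm:main}--\ref{thm:EB} are optimal up to $C_q$. The threshold in \eqref{eq:tail} is optimal up to a factor of at most $C_q\{\log(e\kappa)\}^{1-1/q}$, and \eqref{eq:bdd1} is optimal when also $A\ge n$. For bounded classes one may hope for
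\[
\bP\big(|Z-\tilde Z|>Cb\{v\log(An)+x\}/\sqrt n\big)\le e^{-x},\qquad x>0.
\]
We do not prove this. We obtain this rate in mean, and higher moments with the loss shown in \eqref{eq:bddr}.
\end{remark}

\section{Auxiliary results for finite maxima}\label{sec:aux}

Let $p\ge2$ and $\mu\in\R^p$. Let $\xi_1,\dots,\xi_n$ be independent vectors in $\R^p$ with $\|\xi_i\|\le b$. In the first two theorems they are centered, $\Sigma=\sum_i\bE\xi_i\xi_i^T$, $Y\sim N(0,\Sigma)$, and
\[
V=\max_j\Big(\mu_j+\sum_i\xi_{ij}\Big),\qquad\tilde V=\max_j(\mu_j+Y_j).
\]
Nothing is assumed about $\Sigma$, not even about its diagonal.

\begin{theorem}\label{thm:Wr}
For $r\ge1$ and $\ell=r(r+\log p)$, we have $W_r(V,\tilde V)\le Cb\,\ell\log(e+n/\ell)$.
\end{theorem}

\begin{theorem}\label{thm:W1}
We have $W_1(V,\tilde V)\le Cb\log(pn)$.
\end{theorem}

\begin{theorem}\label{thm:conc}
Let $V^e=\max_j(\mu_j+\sum_ie_i\xi_{ij})$, with $(e_i)$ independent of $(\xi_i)$. Let $V'$ be an independent copy of $V^e$. For $r\ge2$, we have $W_r(V^e,V'\mid\xi_1^n)\le C_rb\log p$.
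\end{theorem}

\section{Proofs for Section \ref{sec:main}}\label{sec:proofs}

We always use the quantile coupling, built from the auxiliary uniform variable. For the bootstraps it is built conditionally on $X_1^n$. It minimizes the expectation of every convex function of the difference, so it suffices to bound such expectations under some coupling.

By (A), each supremum is an increasing limit of maxima over finite subclasses. By Lemma \ref{lem:max} and dominated convergence, the limit holds in $L^q$, and in every $L^r$ when $F$ is bounded. A subclass is VC type with constants $2A,v$. We may thus assume that $\mF$ is finite. The covering bound then extends to non-discrete $Q$, with $CA$ in place of $A$, by approximating $Q$ with empirical measures. Such changes multiply $\kappa$ by at most a constant.

We multiply all suprema by $\sqrt n$ and absorb this factor in $B$. Write
\[
T(x)=\max_{f\in\mF}\{B(f)+x(f)\},\qquad\bS=\sqrt n\,\bG_n .
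\]
Note that $|T(x)-T(x')|\le\|x-x'\|_\mF$.

\subsection{Proof of Theorem \ref{thm:bdd}}
For $\eps\in(0,1]$, split $\mF$ into $p$ cells of $L^2(P)$-diameter at most $\eps b$, where $\log p\le K_\eps:=Cv\log(A/\eps)$. We repeat a cell if $p=1$. Pick $f_j$ in the $j$th cell, and let $\mu_j$ be the maximum of $B$ on that cell. Put $\mF_\eps=\{f-f':f,f'\in\mF,\ \|f-f'\|_{P,2}\le\eps b\}$. For linear $x$,
\begin{equation}\label{eq:disc}
\big|T(x)-\max_j\{\mu_j+x(f_j)\}\big|\le\|x\|_{\mF_\eps}.
\end{equation}
The class $\mF_\eps$ is VC type with envelope $2b$ and constants $CA,2v$. For $x=\bS$ and $x=\sqrt nG_P$, Lemma \ref{lem:max} bounds the $L^r$ norm of the right side of \eqref{eq:disc} by
\[
Cb\{\eps\sqrt{n(K_\eps+r)}+K_\eps+r\}.
\]
Let $\xi_i=(f_j(X_i)-Pf_j)_j$. Taking $\eps=n^{-1/2}$ and applying Theorem \ref{thm:W1} gives \eqref{eq:bdd1}. Taking $\eps^2=\lambda/(\lambda+n)$, we have $r(r+K_\eps)\le C\lambda\log(e+n/\lambda)$, and Theorem \ref{thm:Wr} gives \eqref{eq:bddr}. \qed

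\subsection{Proof of Theorem \ref{thm:main}}
Rescale so that $nb^q=1$. Then $nPF^q\le1$ and $\sqrt n\delta_n=1$. Fix $r\ge q$, and put
\[
\lambda=r(r+\kappa),\qquad b_k=\lambda^{-1/q}2^{1-k}.
\]
Let $m\ge1$ be the least integer with $\lambda2^{mq}\ge n$. Define the shells
\[
E_0=\{F>b_1\},\quad E_k=\{b_{k+1}<F\le b_k\}\ \ (1\le k<m),\quad E_m=\{F\le b_m\}.
\]
Let $n_k=nP(E_k)$, let $\hat n_k$ be the number of observations in $E_k$, and let $P_k=P(\cdot\mid E_k)$. Null shells are omitted. By Markov's inequality and the choice of $m$,
\begin{equation}\label{eq:shell}
n_0+\dots+n_k\le\lambda2^{kq},\qquad 0\le k\le m.
\end{equation}

{\bf Step 1}. We remove $E_0$. Put $U_i=(F1_{E_0})(X_i)$, so that $n\bE U_1\le b_1^{1-q}=\lambda^{1-1/q}$. Then
\[
\max_f|\bS(f1_{E_0})|\le\lambda^{1-1/q}+\sum_iU_i1\{U_i\le1\}+\sum_iU_i1\{U_i>1\}.
\]
We use Lemma \ref{lem:sums} and $r\le\lambda^{1/2}\le\lambda^{1-1/q}$. The first sum has $L^r$ norm at most $C\lambda^{1-1/q}$, and the second has $L^q$ norm at most $C_q$. Since $nP(F^21_{E_0})\le b_1^{2-q}$, Lemma \ref{lem:max}(a) gives
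\[
\big\|\max_f|\sqrt nG_P(f1_{E_0})|\big\|_r\le Cb_1^{1-q/2}\sqrt\lambda=C\lambda^{1-1/q}.
\]

{\bf Step 2}. The remaining parts of the two processes are
\begin{align*}
\bS(f1_{E_0^c})&=\sum_{k=1}^m\Big\{\sum_{i:X_i\in E_k}(f(X_i)-P_kf)+(\hat n_k-n_k)P_kf\Big\},\\
\sqrt nG_P(f1_{E_0^c})&\stackrel d=\sum_{k=1}^m\big\{\sqrt{n_k}\,G_{P_k}f+\eta_kP_kf\big\}.
\end{align*}
Here $\eta_0,\dots,\eta_m$ are $\sqrt n$ times the increments of a Brownian bridge over consecutive intervals of lengths $P(E_0),\dots,P(E_m)$. The $G_{P_k}$ are independent of each other and of everything else. The second identity follows by comparing covariances.

Replace the inner sums by $\sqrt{\hat n_k}G_{P_k}$, one shell at a time. At the $k$th replacement, condition on the shell labels of all observations and on all terms from the other shells. Those terms become part of the drift, and the observations in $E_k$ are i.i.d. with law $P_k$. By \eqref{eq:bddr}, the cost in $W_r$ is at most
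\[
Cb_k\lambda\,\|\log^2(e+\hat n_k/\lambda)\|_r\le C_qb_k\lambda k^2 .
\]
The last inequality holds because $\|\hat n_k\|_{2r}\le C\lambda2^{kq}$, by \eqref{eq:shell} and Lemma \ref{lem:sums}.

{\bf Step 3}. We have $|\sqrt{\hat n_k}-\sqrt{n_k}|\le\min\{|\hat n_k-n_k|/\sqrt{n_k},|\hat n_k-n_k|^{1/2}\}$. Lemma \ref{lem:sums} therefore gives $\|\sqrt{\hat n_k}-\sqrt{n_k}\|_r\le C\sqrt r$. By Lemma \ref{lem:max}(a), replacing $\sqrt{\hat n_k}$ with $\sqrt{n_k}$ costs at most $Cb_k\sqrt\lambda$.

Next, by \eqref{eq:shell} and Lemma \ref{lem:MvZ} with $d=n\wedge\lambda2^{kq}$, there is a joint construction in which
\[
\|\hat n_k-n_k-\eta_k\|_r\le C\{\log(\lambda2^{kq})+r\}\le C_qk\lambda\quad\text{for all }k\ge1.
\]
Since $|P_kf|\le b_k$, replacing $\hat n_k-n_k$ with $\eta_k$ costs at most $C_qb_k\lambda k$. The total cost of Steps 2 and 3 is at most $C_q\lambda\sum_kb_kk^2\le C_q\lambda^{1-1/q}$.

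{\bf Step 4}. Gluing these couplings gives one in which the difference $\Delta=T(\bS)-T(\sqrt nG_P)$ satisfies
\[
|\Delta|\le R_1+R_2,\qquad\|R_1\|_r\le C_q\lambda^{1-1/q},\qquad\|R_2\|_q\le C_q.
\]
The choice $r=q$ proves \eqref{eq:main}. For $t>0$, the inequality $(x-t)_+^q\le x^rt^{q-r}$ for $x\ge0$ gives
\[
t^{-q}\,\bE(|\Delta|-t)_+^q\le2^q\big\{(C_q\lambda^{1-1/q}/t)^r+(C_q/t)^q\big\}.
\]
This passes to the quantile coupling, and the left side dominates $\bP(|\Delta|>2t)$. Take $r=q+\log(1/\gamma)$, and let $t$ be a large multiple of $\lambda^{1-1/q}+\gamma^{-1/q}$. As $\log^2(e/\gamma)\le C_q\gamma^{-1/q}$, we obtain \eqref{eq:tail}. \qed

\subsection{Proof of Theorem \ref{thm:MB}}
Let $\bS^ef=\sum_ie_if(X_i)$. Let $G_P^\circ$ be the centered Gaussian process with covariance $P(ff')$, independent of the sample.

{\bf Step 1}. We claim that if $F\le b$, then
\begin{equation}\label{eq:mbb}
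W_q\big(T(\bS^e),T(\sqrt nG_P^\circ)\mid X_1^n\big)\le C_q\omega,\qquad\omega:=b\kappa(1+n/\kappa)^{1/(2q)}.
\end{equation}
The functions $(y,x)\mapsto yf(x)$ on $\R\times S$ form a VC type class with envelope $b|y|$, as one sees by reweighting $Q$ by $y^2$. Under $N(0,1)\times P$, their Gaussian process is $G_P^\circ$. Theorem \ref{thm:main} with exponent $2q$ thus bounds the unconditional distance by $C_q\omega$. This holds for any drift, for any subclass, and also for $\mF_\eps$.

Use \eqref{eq:disc} with $\eps^2=\kappa/(\kappa+n)$, so that $bK_\eps\le C_q\omega$. By Lemma \ref{lem:max}(a), the $L^q$ norm of $\|\sqrt nG_P^\circ\|_{\mF_\eps}$ is at most $C_q\omega$. By the unconditional bound with zero drift, so is that of $\|\bS^e\|_{\mF_\eps}$. For the discretized maxima, Theorem \ref{thm:conc} compares the conditional law with the unconditional one at cost $C_qbK_\eps$. The triangle inequality proves \eqref{eq:mbb}.

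{\bf Step 2}. In the general case, rescale so that $nb^q=1$. With $\bar e=n^{-1}\sum_ie_i$,
\[
\sqrt n\,\bG_n^ef=\bS^e(f-Pf)-\sqrt n\,\bar e\,\bG_nf.
\]
By Lemma \ref{lem:max}(c), the last term contributes at most $C_q\sqrt\kappa\le C_q\kappa^{1-1/q}$ in $L^q$. Intersecting an $L^2(Q)$-cover with an $L^2(P)$-cover shows that $\{f-Pf\}$ is VC type with envelope $F+\|F\|_{P,2}$ and constants $CA,2v$. After rescaling again, we may thus assume that $Pf=0$, and compare $T(\bS^e)$ with $T(\sqrt nG_P)$.

Take the shells of the previous proof with $r=q$, so that $\kappa\le\lambda\le C_q\kappa$. Now $\sqrt nG_P\stackrel d=\sum_{k=0}^m\sqrt{n_k}G_{P_k}^\circ$, with independent terms. As in Step 1 of that proof, $\sum_i|e_i|U_i$ and $\sqrt{n_0}\|G^\circ_{P_0}\|_\mF$ have $L^q$ norms at most $C_q\kappa^{1-1/q}$.

For $k\ge1$, replace $\sum_{i:X_i\in E_k}e_if(X_i)$ by $\sqrt{\hat n_k}G^\circ_{P_k}f$. Here we condition on the sample, and on the multipliers and Gaussian terms of the other shells. By \eqref{eq:mbb} and \eqref{eq:shell}, the cost in $W_q(\cdot,\cdot\mid X_1^n)$ is at most $C_qb_k\kappa2^{k/2}$. Replacing $\hat n_k$ by $n_k$ then costs at most $C_qb_k\sqrt\kappa$, and yields a process independent of the sample. These costs sum to at most $C_q\kappa^{1-1/q}$. \qed

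\subsection{Proof of Theorem \ref{thm:EB}}
Given $X_1^n$, the process $\bG_n^*$ is the empirical process of $n$ draws from $P_n$, and $\bG_n^e$ has the law of $G_{P_n}$. Apply \eqref{eq:main} to $P_n$, raise it to the power $q$, and use $\bE P_nF^q\le b^q$. This gives $W_q(Z^*,Z^e\mid X_1^n)\le C_q\kappa^{1-1/q}\delta_n$. Theorem \ref{thm:MB} completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:lower}}
Let $X=(\iota,\eps_1,\dots,\eps_p)$, where $\iota$ is Bernoulli with mean $k/n$, the $\eps_j$ are random signs, and all are independent. Put $f_j(X)=w\iota\eps_j$ and $F=w\iota$. Condition (B) holds when $p\le A^v$, and (C) holds for $w=b(n/k)^{1/q}$. Also $\sqrt n\tilde Z\stackrel d=w\sqrt k\max_jg_j$, with independent standard normal $g_j$.

For (i), take $p=\lfloor A^v\rfloor$ and $k=c\kappa$. If $c$ is small and $\kappa$ is large, then $\sqrt n\tilde Z\ge9wk$ with probability at least $3/4$. On the other hand, $\sqrt nV$ is at most $w\sum_i\iota_i$, $w\sum_i|e_i-\bar e|\iota_i$ or $w\sum_i|N_i-1|\iota_i$ in the three cases. Each of these has mean at most $2wk$, so $\sqrt nV\le8wk$ with probability at least $3/4$. Hence $\tilde Z-V\ge wk/\sqrt n$ with probability at least $1/2$. For the bounded case take $w=b$.

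For (ii), take $p=1$ and $k=\gamma$. Then $\bP(\sqrt n|Z|=w)\ge\gamma(1-\gamma)\ge\gamma/2$, whereas $\bP(\sqrt n|\tilde Z|>w/2)\le\gamma/4$ for small $\gamma$. \qed

\section{Proofs for Section \ref{sec:aux}}\label{sec:proofsaux}

\subsection{Two lemmas on polyhedra}
Let $g$ be standard Gaussian in $\R^d$. For a polyhedron $H$ of positive measure, write $\bE_H$ for expectation given $g\in H$, and put
\[
\Lambda(H)=\bE_H[d-|g|^2].
\]
This is the derivative at $\rho=0$ of $\log\Phi((1+\rho)H)$. That function is concave, so it is bounded above by its tangent. We need a bound in the other direction.

\begin{lemma}\label{lem:dilation}
There is a universal $c\in(0,1/2)$ with the following property. Let $K\ge1$ and $d\le e^K$. Let $H$ be an intersection of at most $e^K$ closed half-spaces, with $\Phi(H)\ge e^{-K}$. Then, for $\rho=c/K$,
\[
\log\frac{\Phi((1+\rho)H)}{\Phi(H)}\ge\frac\rho2\Lambda(H)-1 .
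\]
\end{lemma}

\begin{proof}
Write $H=\{x:\ip{\nu_k}x\le z_k\text{ for all }k\}$ with $|\nu_k|=1$. Let $\Pi$ be the Euclidean projection onto $H$.

{\bf Step 1}. For $g\in H$, consider all representations
\[
g=(1-\rho)a+\rho w,\qquad a,w\in H,
\]
and choose the unique one that minimizes $|w|$. The admissible $w$ form a convex set containing $g$, so
\begin{equation}\label{eq:wg}
|w|^2\le\ip gw\le|g|^2 .
\end{equation}
By the Kuhn--Tucker conditions, a representation is optimal if and only if
\begin{equation}\label{eq:KT}
w=\Pi\eta\quad\text{for some }\eta=\sum\nolimits_k\beta_k\nu_k\text{ with }\beta_k\ge0,
\end{equation}
where only constraints active at $a$ appear in the sum.

This criterion does not involve the coefficient of $w$. Hence $(a,w)$ also minimizes $|w|$ among the representations of $g+\rho w$ in the form $(1-\rho)a+2\rho w$. It follows that $g\mapsto g+\rho w$ is injective. By convexity it maps $H$ into $(1+\rho)H$.

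{\bf Step 2}. The Kuhn--Tucker conditions are linear once the constraints active at $a$ and at $w$ are fixed. So $w(g)$ is continuous and piecewise affine, and almost every $g$ has a neighborhood on which both active sets are constant. On such a neighborhood, let $\Pi_0$ be the orthogonal projection onto the span of the normals active at $a$, and let $N$ be its rank.

There $w$ is the solution of least norm to the active equations, and these involve $g$ only through $\Pi_0g$. Moreover, $\Pi_0(g-\rho w)$ is constant. Thus the matrix $R=\rho\nabla w$ satisfies $R=R\Pi_0$ and $\Pi_0R=\Pi_0$. So $R^2=R$ and $R$ has rank $N$. In particular $\operatorname{tr}R=N$ and $\det(I+R)=2^N$.

A change of variables, Jensen's inequality and \eqref{eq:wg} now give
\begin{equation}\label{eq:jac}
\begin{split}
\log\frac{\Phi((1+\rho)H)}{\Phi(H)}&\ge\log\bE_H\big[2^Ne^{-\rho\ip gw-\rho^2|w|^2/2}\big]\\
&\ge(\log2)\,\bE_HN-\tfrac32\rho\,\bE_H\ip gw .
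\end{split}
\end{equation}
If $g$ lies on a facet, then so do $a$ and $w$. The field $w-g$ is therefore tangent to $\partial H$. The divergence theorem applied to $(w-g)\varphi$ yields
\begin{equation}\label{eq:flux}
\Lambda(H)=\rho^{-1}\bE_HN-\bE_H\ip gw\le\rho^{-1}\bE_HN .
\end{equation}

{\bf Step 3}. We show that
\begin{equation}\label{eq:sparse}
\bE_H\ip gw\le32K\,\bE_HN+CK .
\end{equation}
By Carath\'eodory's theorem, we may take at most $N$ nonzero $\beta_k$ in \eqref{eq:KT}. Put $\tau(g)=\min_k(z_k-\ip{\nu_k}g)$. If the $k$th constraint is active at $a$, then
\[
\ip{\nu_k}{g-w}=\frac{1-\rho}\rho\ip{\nu_k}{a-g}\ge\tau(g).
\]
Since $w=\Pi\eta$ and $g\in H$, it follows that
\[
\tau(g)\sum\nolimits_k\beta_k\le\ip\eta{g-w}\le\ip w{g-w}\le|g|^2.
\]

Let $\Omega=\{|g|\le e^{2K},\ \tau(g)\ge e^{-6K}\}$. We have $\bE_H|g|^4\le3e^{3K}$ and $\bE_H1\{\tau<s\}\le e^{2K}s$. With \eqref{eq:wg}, these give $\bE_H[\ip gw1_{\Omega^c}]\le4$.

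On $\Omega$ every $\beta_k$ is at most $e^{10K}$. Round each one down to a multiple of $e^{-3K}$, call the resulting vector $\hat\eta$, and put $\hat w=\Pi\hat\eta$. Then $|w-\hat w|\le e^{-2K}$, and $\hat w$ lies in a deterministic set $\mathcal N_N$ with at most $e^{15KN}$ elements. Define
\[
\chi(x)=\ip gx-\tfrac12|x|^2,\qquad\Xi=\sum_{j\ge0}e^{-16Kj}\sum_{x\in\mathcal N_j}e^{\chi(x)} .
\]
Then $\bE\,\Xi\le2$, so $\bE_H\log(1+\Xi)\le\log(1+2e^K)$. On $\Omega$, by \eqref{eq:wg},
\[
\tfrac12\ip gw\le\chi(w)\le\chi(\hat w)+3\le16KN+\log(1+\Xi)+3 .
\]
This proves \eqref{eq:sparse}. If $c$ is small, \eqref{eq:sparse} shows that the right side of \eqref{eq:jac} is at least $\frac12\bE_HN-1$. The lemma follows from \eqref{eq:flux}.
\end{proof}

For a $\sigma$-field $\mathcal H$, define
\[
\mathcal K(\mathcal H)=\big|\bE[g\mid\mathcal H]\big|^2+\operatorname{tr}\{I-\operatorname{Cov}(g\mid\mathcal H)\}
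=2\big|\bE[g\mid\mathcal H]\big|^2+d-\bE[|g|^2\mid\mathcal H].
\]
By Jensen's inequality,
\begin{equation}\label{eq:mono}
\mathcal K(\mathcal H)\le\bE[\mathcal K(\mathcal H')\mid\mathcal H]\qquad\text{if }\mathcal H\subset\mathcal H'.
\end{equation}

\begin{lemma}\label{lem:cells}
Let $2\le d\le L$. Suppose that $\R^d$ is partitioned, up to null sets, into at most $L$ polyhedra $H_a$, each an intersection of at most $L$ half-spaces. Fix unit vectors $\theta_a$. Let $a$ be the index of the cell containing $g$, and let $t=\ip{\theta_a}g$. Then, for $r\ge1$,
\[
\|\mathcal K(\sigma(a,t))_+\|_r\le Cr(r+\log L).
\]
\end{lemma}

\begin{proof}
Let $H_{a,t}=\{x\in\theta_a^\perp:t\theta_a+x\in H_a\}$ and $s=-\log\Phi(H_{a,t})$. The pair $(a,t)$ has density $\varphi(t)\Phi(H_{a,t})$. Hence $\bE e^s\le L$ and $\bE e^{t^2/4}\le\sqrt2L$.

Given $(a,t)$, the vector $g-t\theta_a$ is a standard Gaussian conditioned on $H_{a,t}$. Its mean $\bar x$ satisfies $e^{|\bar x|^2}\le e^se^{|\bar x|^2/2}$, by Jensen's inequality applied to $e^{\ip{\bar x}\cdot}$. So $|\bar x|^2\le2s$ and
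\[
\mathcal K(\sigma(a,t))\le1+t^2+4s+\Lambda(H_{a,t}).
\]

Fix $x\ge1$, and put $K=x+\log L$ and $\rho=c/K$. The dilated cells $(1+\rho)H_a$ also form a partition. Therefore
\[
\varrho=\frac{\varphi((1+\rho)t)\,\Phi((1+\rho)H_{a,t})}{\varphi(t)\,\Phi(H_{a,t})}
\]
has mean at most one. With probability at least $1-4e^{-x}$, we have $s\le K$, $t^2\le4K$ and $\log\varrho\le x$. On this event Lemma \ref{lem:dilation} gives $\frac\rho2\Lambda(H_{a,t})-1\le x+6\rho K$. Hence $\mathcal K(\sigma(a,t))\le Cx(x+\log L)$. Integrating this tail bound proves the lemma.
\end{proof}

\subsection{Smoothing}
For $x\in\R^p$, let $s_0(x)=(1+\sum_je^{x_j})^{-1}$ and $s_j(x)=e^{x_j}s_0(x)$. Fix a $p\times p$ matrix $\Gamma$, and let $g$ be standard Gaussian in $\R^p$. For $1\le j\le p$ and $0\le k\le p$, define
\begin{gather*}
\Psi(x)=\bE s_0(x+\Gamma g),\qquad\psi_{jk}(x)=\bE(s_0s_js_k)(x+\Gamma g),\\
\psi_j=\sum\nolimits_k\psi_{jk},\qquad\psi=\sum\nolimits_j\psi_j .
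\end{gather*}
With the convention $u_0=0$, differentiation gives
\begin{equation}\label{eq:der}
\partial_u\Psi=-\sum\nolimits_ju_j\psi_j,\qquad\partial_u\psi_j=\sum\nolimits_k(u_j-2u_k)\psi_{jk}.
\end{equation}

These functions describe a perturbed maximum. Let $\zeta_k,\zeta_k'$, $0\le k\le p$, be independent standard Gumbel variables. Put
\[
M(x)=\max_{1\le j\le p}\{(x+\Gamma g)_j+\zeta_j\}-\zeta_0,
\]
and let $J$ be the maximizing index. Let $J'\in\{0,\dots,p\}$ index the largest coordinate of $(M(x),x+\Gamma g)+\zeta'$. Given $g$, the triple $(J,J',M(x))$ has density $(s_0s_js_k)(x+\Gamma g-y\one)$ at $(j,k,y)$. In particular, $M(x)$ has distribution function $\Psi(x-y\one)$ and density $\psi(x-y\one)$. The Gumbel tails give
\begin{equation}\label{eq:smooth}
\|M(x)-\max_j(x+\Gamma g)_j\|_r\le C(r+\log p).
\end{equation}

For $\phi$ equal to one of the $\psi_j$ or $\psi_{jk}$, write $m_u=\partial_u\log\phi$ and $c_{uu'}=-\partial_u\partial_{u'}\log\phi$. Thus $\partial_u^2\phi=\phi(m_u^2-c_{uu})$. Define
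\[
D_u=\sum_{j,k}\psi_{jk}(m_u^2+c_{uu}),\qquad D=\sum_{l=1}^pD_{\Gamma_l},
\]
where $m_u,c_{uu}$ are those of $\psi_{jk}$, and $\Gamma_l$ is the $l$th column of $\Gamma$. Note that $D_u$ is a quadratic form in $u$.

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item[(a)] Each $\phi$ is log-concave and satisfies $|m_u|\le5\|u\|$, $c_{uu}\le3\|u\|^2$ and $-\Gamma^T(\nabla^2\log\phi)\Gamma\preceq I$. Moreover,
\[
|\partial_{u'}(\phi m_u^2)|\le7\|u'\|\,\phi(m_u^2+c_{uu}).
\]
\item[(b)] We have
\begin{align*}
D_u&\le28\|u\|^2\psi,&(\partial_u^2\Psi)^2&\le\|u\|^2\psi D_u,\\
|\partial_{u'}\partial_u^2\Psi|&\le\|u'\|D_u,&|\partial_{u'}D_u|&\le17\|u'\|D_u.
\end{align*}
\item[(c)] For all $x\in\R^p$ and $r\ge1$,
\[
\int_\R\big\{(D/\psi)^r\psi\big\}(x-y\one)\,dy\le\{Cr(r+\log p)\}^r .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\phi(x)=\bE e^{l(x+\Gamma g)}$, where $l$ is $\log(s_0s_j)$ or $\log(s_0s_js_k)$. Then $|\partial_ul|\le5\|u\|$ and $0\le-\partial_u^2l\le3\|u\|^2$. Log-concavity follows from Lemma \ref{lem:BL}.

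Let $\bE_*$ denote expectation under the law of $g$ tilted by $e^{l(x+\Gamma g)}$. Then $m_u=\bE_*\partial_ul$ and $c_{uu}=-\bE_*\partial_u^2l-\operatorname{Var}_*(\partial_ul)$. Gaussian integration by parts gives
\begin{equation}\label{eq:post}
\Gamma^T\nabla\log\phi=\bE_*g,\qquad-\Gamma^T(\nabla^2\log\phi)\Gamma=I-\operatorname{Cov}_*(g).
\end{equation}
This proves the first three bounds. For the last, use $\partial_{u'}(\phi m_u^2)=\phi(m_{u'}m_u^2-2m_uc_{uu'})$ and $c_{uu'}^2\le c_{uu}c_{u'u'}$.

(b) The first three inequalities follow from (a), \eqref{eq:der}, the Cauchy--Schwarz inequality and $\sum_{j,k}|\partial_u^2\psi_{jk}|\le D_u$. For the fourth, write
\begin{equation}\label{eq:D}
D_u=2\sum_{j,k}\psi_{jk}m_u^2-\partial_u^2\psi .
\end{equation}
Part (a) controls the derivative of the sum, and \eqref{eq:der} gives $|\partial_{u'}\partial_u^2\psi|\le3\|u'\|D_u$.

(c) Let $\mathcal H=\sigma(J,J',M(x))$. The tilted law for $\psi_{jk}$ at $x-y\one$ is the law of $g$ given $(J,J',M(x))=(j,k,y)$. By \eqref{eq:post},
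\[
(D/\psi)(x-y\one)=\bE[\mathcal K(\mathcal H)\mid M(x)=y].
\]
For almost all $(\zeta,\zeta')$, the values of $(J,J')$ partition the space of $g$ into at most $p(p+1)$ polyhedra, each defined by at most $2p$ inequalities. On each cell $M(x)$ is an affine function of $g$. Take $\theta_a$ along its gradient, or arbitrary if the gradient vanishes. Then $\mathcal H\subset\sigma(\zeta,\zeta',a,t)$. The claim follows from \eqref{eq:mono}, Jensen's inequality, and Lemma \ref{lem:cells} applied given $(\zeta,\zeta')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Wr}}
For $t\in[0,1]$, take $\Gamma=(t\Sigma)^{1/2}$ and $x=\mu+\sqrt{1-t}\sum_i\xi_i$. Let $(\xi_i')$ be an independent copy of $(\xi_i)$, and let $\vartheta$ be an independent uniform variable on $[0,1]$. Put
\[
x_i=x+\sqrt{1-t}\,(\vartheta\xi_i'-\xi_i),\qquad\text{so that}\quad\|x_i-x\|\le2b.
\]
Let $\Theta$ be a smooth function of $(t,x)$ with $\partial_t\Theta$, $\nabla\Theta$ and $\nabla^2\Theta$ bounded. Leaving out $\xi_i$ and using $\bE\xi_i=0$, we get
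\begin{equation}\label{eq:stein}
\frac d{dt}\bE\Theta(x)=\bE\,\partial_t\Theta(x)-\frac12\sum_i\bE\,\partial_{\xi_i'}^2\Theta(x_i).
\end{equation}

Rescale so that $b=1$. Let $H_t(y)=\bE\Psi(x-y\one)$ be the distribution function of $M(x)$, with density $h_t>0$ and quantile function $Q_t$. The function $\Psi$ solves the heat equation $\partial_t\Psi=\frac12\sum_i\bE\partial_{\xi_i'}^2\Psi$. By \eqref{eq:stein} and Lemma \ref{lem:smooth}(b),
\[
|\partial_tH_t(y)|\le C\sum_i\bE D_{\xi_i'}(x-y\one)\le C\min\big\{nh_t(y),\ t^{-1}\bE D(x-y\one)\big\}.
\]
Here we used that $D_u$ is quadratic in $u$ and that $\Gamma\Gamma^T=t\Sigma$.

Now $\partial_tQ_t=-(\partial_tH_t/h_t)\circ Q_t$. Jensen's inequality and Lemma \ref{lem:smooth}(c) give
\[
\|\partial_tQ_t\|_{L^r(0,1)}=\Big(\int|\partial_tH_t/h_t|^rh_t\,dy\Big)^{1/r}\le C\min\{n,\ell/t\}.
\]
Integration over $t$ yields $\|Q_1-Q_0\|_{L^r(0,1)}\le C\ell\log(e+n/\ell)$. Applying \eqref{eq:smooth} at $t=0$ and $t=1$ finishes the proof. \qed

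\subsection{Proof of Theorem \ref{thm:W1}}
We keep the same interpolation, and rescale so that $b$ is a small universal constant. A smooth $1$-Lipschitz function is a difference of two smooth functions with derivatives in $[1,3]$. Let $h$ be such a function, and put $U(x)=\bE h(M(x))$. By Kantorovich duality and \eqref{eq:smooth}, it suffices to show that $\bE U(x)$ differs by at most $C\log(pn)$ between $t=0$ and $t=1$.

In this proof $m_u,c_{uu}$ refer to $\psi_j$. Integrals are over $y\in\R$, with $\psi_j,m_u,c_{uu}$ evaluated at $x-y\one$. Put
\[
\pi_j=\partial_jU=\int h'(y)\psi_j,\qquad I_u=\sum_j\int\psi_jm_u^2,\qquad\tilde I_u=\sum_j\frac{(\partial_u\pi_j)^2}{\pi_j}.
\]
Note that $1\le\sum_j\pi_j\le3$ and $|\partial_u\log\pi_j|\le5\|u\|$.

{\bf Step 1}. Differentiating $\sum_j\int\psi_j=1$ twice gives $\sum_j\int\psi_jc_{uu}=I_u$. With Lemma \ref{lem:smooth}(a), this implies
\begin{equation}\label{eq:stab}
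|\partial_{u'}\partial_u^2U|+|\partial_{u'}I_u|+|\partial_{u'}\tilde I_u|\le C\|u'\|I_u .
\end{equation}
For the third term we also used $|\partial_{u'}\partial_u\psi_j|\le5\|u'\|\psi_j(|m_u|+c_{uu}^{1/2})$ and the Cauchy--Schwarz inequality, which gives $\tilde I_u\le3I_u$ and $\sum_j(\partial_{u'}\partial_u\pi_j)^2/\pi_j\le C\|u'\|^2I_u$.

Let $\bE_j$ and $\operatorname{Var}_j$ refer to the log-concave density in $y$ proportional to $\psi_j$. Since $1\le h'\le3$, we have $|\partial_u\log\pi_j-\bE_jm_u|\le3(\operatorname{Var}_jm_u)^{1/2}$. Hence
\[
I_u\le2\tilde I_u+19\sum_j\Big(\int\psi_j\Big)\operatorname{Var}_jm_u .
\]
By Lemma \ref{lem:BL}, $\operatorname{Var}_jm_u\le\bE_j[c_{u\one}^2/c_{\one\one}]$. The matrix bound in Lemma \ref{lem:smooth}(a) gives $\sum_lc_{\Gamma_l\one}^2\le c_{\one\one}$. Therefore $\sum_l\operatorname{Var}_jm_{\Gamma_l}\le1$. Combining this with $I_u\le25\|u\|^2$, we obtain at every fixed point
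\begin{equation}\label{eq:fisher}
\sum_i\bE I_{\xi_i'}\le2\sum_i\bE\tilde I_{\xi_i'}+C\min\{n,1/t\}.
\end{equation}

{\bf Step 2}. We modify $U$ so as to gain a multiple of $\tilde I$. For $|\eps|\le1/10$, define $\bar x$ by
\[
\bar x_j=x_j-\eps\log\pi_j(\bar x),\qquad1\le j\le p.
\]
The right side is a $\frac12$-contraction in the maximum norm. So $\bar x$ exists, is unique, is smooth in $(x,t,\eps)$, and is $2$-Lipschitz in $x$. Set
\[
\bar U(x)=U(\bar x)+\eps\sum_j\pi_j(\bar x).
\]
When we differentiate, the terms involving derivatives of $\pi$ cancel, leaving
\[
\nabla\bar U(x)=\pi(\bar x),\quad\partial_t\bar U(x)=(\partial_tU)(\bar x),\quad\partial_\eps\bar U(x)=\sum_j\pi_j(\bar x)\{1-\log\pi_j(\bar x)\}.
\]
The last identity shows that $|\bar U-U|\le C\log p$.

Let $\mathsf A$ be the linear map $(\mathsf Au)_j=\partial_u\log\pi_j(\bar x)$. It is self-adjoint for the inner product $\ip u{u'}_\pi=\sum_j\pi_j(\bar x)u_ju_j'$, since $\ip{u'}{\mathsf Au}_\pi=\partial_{u'}\partial_uU(\bar x)$. Its eigenvalues lie in $[-5,5]$. As $\partial_u\bar x=(I+\eps\mathsf A)^{-1}u$,
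\[
\partial_u^2\bar U(x)=\partial_u^2U(\bar x)-\eps\ip{\mathsf Au}{(I+\eps\mathsf A)^{-1}\mathsf Au}_\pi .
\]
The last inner product is at least $\frac23\ip{\mathsf Au}{\mathsf Au}_\pi=\frac23\tilde I_u(\bar x)$.

{\bf Step 3}. Take $\eps=\pm1/10$ and apply \eqref{eq:stein} to $\bar U$. The images of $x_i$ and $x$ under the map $x\mapsto\bar x$ are within $4b$ of each other. So Step 2 and \eqref{eq:stab} give
\begin{align*}
\pm\frac d{dt}\bE\bar U(x)&=\pm\frac12\sum_i\bE\big[\partial_{\xi_i'}^2U(\bar x)-\partial_{\xi_i'}^2\bar U(x_i)\big]\\
&\ge\frac12\sum_i\bE\Big[\frac1{15}\tilde I_{\xi_i'}(\bar x)-Cb\,I_{\xi_i'}(\bar x)\Big].
\end{align*}
The point $\bar x$ is independent of $(\xi_i')$. If $b$ is small enough, \eqref{eq:fisher} shows that the right side is at least $-C\min\{n,1/t\}$. Integrate over $t$ for both signs, and use $|\bar U-U|\le C\log p$. \qed

\subsection{Proof of Theorem \ref{thm:conc}}
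Let $b=1$ and $\Gamma=(\sum_i\xi_i\xi_i^T)^{1/2}$. Let $Q(\tau)$, $0<\tau<1$, be the quantile function of $M(\mu)$ given $\xi_1^n$. Let $Q_i$ be the same function with $\xi_i$ replaced by zero. We claim that
\begin{equation}\label{eq:loo}
|Q(\tau)-Q_i(\tau)|^2\le C\,(D_{\xi_i}/\psi)(\mu-Q(\tau)\one).
\end{equation}

Put $u=\xi_i$, and use a superscript $s\in[0,1]$ for objects built from the covariance $\Gamma\Gamma^T-(1-s)uu^T$. By the heat equation and Lemma \ref{lem:smooth}(b),
\begin{equation}\label{eq:speed}
|\partial_sQ^s|=\frac{|\partial_u^2\Psi^s|}{2\psi^s}\le(D_u^s/\psi^s)^{1/2}\le C,
\end{equation}
where the functions are evaluated at $\mu-Q^s\one$. In particular $|Q^s-Q|\le C$.

Each $\phi=\psi_{jk}^s$ satisfies $(\partial_s-\frac12\partial_u^2)(\phi m_u^2)=-\phi c_{uu}^2$. By \eqref{eq:D} and $c_{uu}\le3$, it follows that $(\partial_s-\frac12\partial_u^2)D_u^s\ge-6D_u^s$. Hence, for a standard normal $g_0$,
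\[
D_u^1(x)\ge e^{-6}\,\bE D_u^s(x+\sqrt{1-s}\,g_0u),\qquad\psi^1(x)=\bE\psi^s(x+\sqrt{1-s}\,g_0u).
\]
By Lemma \ref{lem:smooth}, $D_u^s$ and $\psi^s$ change by at most a factor $e^{17\|u'\|}$ under a shift by $u'$. So $D_u^s/\psi^s$ at $\mu-Q^s\one$ is at most $C$ times $D_u^1/\psi^1$ at $\mu-Q\one$. Integrating \eqref{eq:speed} over $s$ proves \eqref{eq:loo}.

Since $\sum_iD_{\xi_i}=D$, Lemma \ref{lem:ES} and Lemma \ref{lem:smooth}(c) give
\[
\int_0^1\bE|Q(\tau)-\bE Q(\tau)|^r\,d\tau\le C_r\,\bE\int\big\{(D/\psi)^{r/2}\psi\big\}(\mu-y\one)\,dy\le C_r(\log p)^{r/2}.
\]
Thus the conditional laws of $M(\mu)$ for two independent samples are at distance at most $C_r\sqrt{\log p}$ in $W_r$, in the $L^r$ sense. Averaging over one of the samples does not increase this distance. The theorem follows from \eqref{eq:smooth}. \qed

\section{Some technical tools}\label{sec:tools}

\begin{lemma}\label{lem:max}
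Let $\mF$ be a countable VC type class with envelope $F$ and constants $A\ge e$, $v\ge1$. Suppose that $\sup_fPf^2\le\sigma^2\le PF^2$, and put $K=v\log(A\|F\|_{P,2}/\sigma)$. For $r\ge1$ and $q\ge2$:
\begin{enumerate}
\item[(a)] $\big\|\|G\|_\mF\big\|_r\le C\sigma\sqrt{K+r}$ for $G=G_P$ and $G=G_P^\circ$;
\item[(b)] if $F\equiv b$, then $\big\|\|\bG_n\|_\mF\big\|_r\le C\{\sigma\sqrt{K+r}+b(K+r)/\sqrt n\}$;
\item[(c)] $\big\|\|\bG_n\|_\mF\big\|_q\le C_q\sqrt{v\log A}\,\|F\|_{P,q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) combines Corollary 2.2.8 and Proposition A.2.1 of \cite{VW96}. Part (b) combines Corollary 5.1 of \cite{CCK14} with Talagrand's inequality \cite{T96}. Part (c) is Theorem 2.14.1 of \cite{VW96}.
\end{proof}

\begin{lemma}[Rosenthal and Bernstein inequalities]\label{lem:sums}
Let $U_i\ge0$ be independent, and put $a=\sum_i\bE U_i$. For $q\ge1$,
\[
\Big\|\sum_iU_i\Big\|_q\le C_q\Big\{a+\Big(\sum_i\bE U_i^q\Big)^{1/q}\Big\}.
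\]
If $U_i\le1$, then $\|\sum_iU_i-a\|_r\le C(\sqrt{ra}+r)$ for $r\ge1$.
\end{lemma}

\begin{lemma}[Mason and van Zwet \cite{MvZ87}]\label{lem:MvZ}
The uniform empirical process $\alpha_n$ and a Brownian bridge $\beta$ can be constructed so that, for all $1\le d\le n$ and $x>0$,
\[
\bP\Big(\sup_{0\le t\le d/n}\sqrt n\,|\alpha_n(t)-\beta(t)|>C\log d+x\Big)\le Ce^{-cx}.
\]
\end{lemma}

\begin{lemma}[Pr\'ekopa; Brascamp and Lieb \cite{BL76}]\label{lem:BL}
Marginals of log-concave functions are log-concave. If $y$ has a smooth log-concave density $e^{-l}$ on $\R$ and $m$ is smooth, then $\operatorname{Var}m(y)\le\bE[m'(y)^2/l''(y)]$, with $0/0=0$.
\end{lemma}

\begin{lemma}\label{lem:ES}
Let $r\ge2$. Let $Q,Q_1,\dots,Q_n\in L^r$ be functions of independent $\xi_1,\dots,\xi_n$, where $Q_i$ does not depend on $\xi_i$. Then
\[
\|Q-\bE Q\|_r\le C_r\Big\|\Big\{\sum_i(Q-Q_i)^2\Big\}^{1/2}\Big\|_r.
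\]
\end{lemma}
\begin{proof}
Let $\bE_i=\bE[\,\cdot\mid\xi_1^i]$. The martingale differences of $Q$ are $(\bE_i-\bE_{i-1})(Q-Q_i)$. Apply Burkholder's square function inequality \cite{B73}, and then Stein's inequality $\|(\sum_i|\bE_ih_i|^2)^{1/2}\|_r\le C_r\|(\sum_ih_i^2)^{1/2}\|_r$ from \cite{St70}.
\end{proof}

\end{document}
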